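\documentclass[a4paper,12pt,centertags]{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\esslim}{ess\,lim}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\B}{\mathscr{B}}
\newcommand{\F}{\mathscr{F}}
\newcommand{\Cl}{\mathscr{C}}
\newcommand{\Dl}{\mathscr{D}}
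\newcommand{\Ml}{\mathscr{M}}
\newcommand{\Vl}{\mathscr{V}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\ep}{\varepsilon}
\newcommand{\uno}{\mathbf{1}}
\newcommand{\ps}[2]{\langle#1,#2\rangle}
\newcommand{\step}[1]{\smallskip\noindent\underline{\textsl{Step #1}.}}

\begin{document}
\title[Strong Markov selections for the Navier-Stokes equations]{Strong Markov
selections and the energy inequality at all times for the 3D stochastic
Navier-Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 76D05; Secondary 60H15, 35Q30, 60J25, 93E20}
\keywords{stochastic Navier-Stokes equations, energy inequality, Leray-Hopf
solutions, Markov selections, strong Markov property, regularisation by noise}

\begin{abstract}
The classical constructions of weak solutions to the three-dimensional
Navier-Stokes equations give the energy inequality only from initial times
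outside an exceptional set. This has been the obstacle to the existence of a
strong Markov solution. We show that an additive non-degenerate noise, however
weak, removes it.

For every initial condition of finite energy we construct a martingale solution
whose trajectories satisfy, with probability one, the energy inequality between
\emph{every} pair of times. In particular they are right-continuous in the
energy space. These solutions can be selected so as to form a strong Markov
process on the energy space, with no auxiliary variable, which is strong Feller
for regular initial conditions.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection*{General overview}
Consider the Navier-Stokes equations on the three-dimensional torus, driven by a
steady force $f$ and by a Wiener process $w$ with covariance $\Q$,
\begin{equation}\label{e:ns}
du+\bigl(Au+B(u,u)\bigr)\,dt=f\,dt+dw .
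\end{equation}
The weak solutions produced by the method of Leray \cite{Ler}, or by its
stochastic counterpart, come with the energy inequality
\begin{equation}\label{e:ei}
|u_t|^2+2\int_s^t|u|_V^2\,dr
\le|u_s|^2+2\int_s^t\ps{f}{u}\,dr+2\int_s^t\ps{u}{dw}+(t-s)\Tr\Q ,
\end{equation}
on which weak-strong uniqueness and the description of singular times rest. The
final time $t$ is arbitrary, but the initial time $s$ has to avoid a null set
that depends on the trajectory. Immediately after an exceptional time $s$ the
energy is larger than $|u_s|^2$: some energy has escaped to infinitely small
scales and then comes back. We call this a \emph{rebound}. Whether each initial
condition admits a solution without rebounds is an old question. It is the same
as asking for a solution that is right-continuous in the energy space $H$.

The question decides whether the velocity is a state variable for the equations.
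After a rebound at time $s$, the rest of the trajectory is not an admissible
solution starting from $u_s$. For this reason the Markov selections of Flandoli
\& Romito \cite{FR} are Markov only at almost every time. Those authors suspected
the difficulty to be intrinsic, and they left the strong Markov property open
\cite[Remark 2.13]{FR}. For non-degenerate noise and regular initial conditions
they proved that a given deterministic time is almost surely not exceptional.
Singular times are random, though, and such a statement gives no information on
what happens at them.

We solve both problems when the noise is non-degenerate. Our main result
(Theorem \ref{t:main}) provides a family $(P_x)_{x\in H}$ of martingale
solutions such that
\begin{itemize}
\item with $P_x$-probability one, \eqref{e:ei} holds for all $0\le s\le t$
simultaneously;
\item $(P_x)_{x\in H}$ is a strong Markov process on $H$.
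\end{itemize}
The initial condition and the force may be arbitrarily large. The noise may be
arbitrarily small, and it may be merely of trace class or as smooth as analytic.

We do not prove uniqueness, which remains the main question raised in \cite{FR},
nor the energy equality. Our solutions may lose energy at a singular time; the
theorem says that it never returns. We do not claim that \emph{every} solution
has this property, and the proof gives nothing when the noise is absent.

\subsection*{Some details on the main results}
A single rebound is easy to remove, by starting a new solution from $u_s$. Each
such restart discards some energy, so a locally finite number of them removes
all rebounds above a given size. The trouble is that small rebounds may
accumulate from the right, and then there is no first one. Letting the size go to
zero does not help, because absence of rebounds is not a closed condition. Energy
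that travels to frequency $N$ and returns becomes a rebound as $N\to\infty$. For
the same reason Krylov's selection principle, which needs compact sets of
solutions, cannot be applied to the solutions without rebounds.

We regard the choice of a continuation at singular times as a control, and
proceed in two steps. First we use Zorn's lemma to find a minimal compact class
of solutions in which restarts are allowed. We show that in this class the
obligation to restart at every large loss of energy does not change the value of
any discounted optimisation problem (Theorem \ref{t:class}). The main point is to
imitate a solution up to a singular time by infinitely many pieces of other
solutions. The noise allows us to match consecutive pieces in total variation.
Errors in total variation are not amplified by the dynamics, so they can be
summed across the singularity.

Optimal solutions may still have rebounds. In the second step we perturb the
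reward so that a prescribed kind of rebound becomes unlikely for all nearly
optimal solutions (Proposition \ref{p:perturb}). After countably many
perturbations we obtain one functional none of whose maximisers has a rebound.
The maximisers form compact convex sets which are stable under conditioning and
concatenation at stopping times, and Krylov's argument applies to them.

Non-degeneracy enters only through Lemma \ref{l:smooth}, a short time estimate
for strong solutions.

\subsection*{Comparison with the literature}
Martingale solutions are constructed in Flandoli \& Gatarek \cite{FG}. Pathwise
forms of the energy inequality, with exceptional times, can be found in Romito
\cite{Rom1} and Agresti \cite{Agr}. Markov solutions were obtained by Da Prato \&
Debussche \cite{DPD}, Debussche \& Odasso \cite{DO} and Flandoli \& Romito
\cite{FR}, and studied further in \cite{GRZ,Rom2,RX}. The Markov property in
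these works concerns deterministic times. Selections are of renewed interest in
view of the non-uniqueness results of Hofmanov\'a, Zhu \& Zhu \cite{HZZ2}, for
solutions outside the Leray class, and of Hou, Wang \& Yang \cite{HWY}, for
deterministic solutions inside it.

Exceptional times can be bypassed by adding to the state a variable which records
the energy, including the part that has disappeared from the velocity. This
device was used by Breit, Feireisl \& Hofmanov\'a \cite{BFH} and, for random
equations, in \cite{CHNR,HZZ1}. It leaves the rebounds in place and does not give
a Markov process on $H$. Restarts have been used to make an energy defect
uniformly small in gas dynamics, see \cite{FLY}.

For the role of continuity in $H$ in the deterministic theory we refer to Ball
\cite{Bal}. Cheskidov \& Luo \cite{CL} construct energy jumps with forces just
outside the natural class. Cheskidov, Dai \& Palasek \cite[Conjecture 1.5]{CDP}
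conjecture that energy can come from infinitely small scales for the unforced
equations. In the opposite direction, the preprint \cite{MT} announces a
deterministic weak solution with the energy equality. We have not verified that
claim and make no use of it.

The final selection follows Krylov \cite{Kry} and Stroock \& Varadhan \cite{SV}.
The passage from short time smoothing of strong solutions to continuity for weak
solutions is the idea of \cite[Section 5]{FR}, applied here to value functions.
The successive perturbations of the reward are in the spirit of Ornstein's
construction of stationary strategies \cite{Orn} and of the variational principle
of Borwein \& Preiss \cite{BP}. In the proof of Lemma \ref{l:smooth} we combine
Girsanov's theorem with a feedback on a growing number of modes, an idea known
from finite time stabilisation \cite{CN}.

\subsection*{Layout of the paper}
Section \ref{s:martingale} contains the definitions and the main theorem. The
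minimal class is constructed in Section \ref{s:classes}, and the perturbation of
the reward in Section \ref{s:perturb}. The main theorem is proved in Section
\ref{s:selection}, and Section \ref{s:consequences} draws a few consequences. The
analytical facts on the equations are proved in two appendices.

\section{The martingale problem for the Navier-Stokes equations}\label{s:martingale}

Let $H$ be the space of square integrable, divergence-free vector fields with
zero mean on the three-dimensional torus, with norm $|\cdot|$. Let $A$ be the
Stokes operator, $V=D(A^{1/2})$, and let $B(u,v)$ be the divergence-free part of
$(u\cdot\nabla)v$. The viscosity is set to one; its value is irrelevant. We write
$\pi_\lambda$ for the spectral projection of $A$ on $[0,\lambda]$. The space of
regular states is
\[
\W=D(A^{3/8}).
\]
The embeddings $V\subset\W\subset H$ are compact, and $\W\subset L^4$.

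\begin{assumption}\label{a:noise}
The force $f$ belongs to $V'$. The covariance $\Q$ is symmetric, positive and of
trace class on $H$. The range of $\Q^{1/2}$ contains every $\pi_\lambda H$, and
there are $C>0$ and $\beta\in(0,1)$ such that
\[
|\Q^{-1/2}\pi_\lambda x|\le C\exp(\lambda^\beta)\,|x|,\qquad x\in H,\ \lambda>0 .
\]
\end{assumption}

This is assumed throughout. It covers the noises of \cite[Assumption 5.10]{FR}.

Let $\Omega=C([0,\infty);D(A)')$, with canonical process $\xi$ and canonical
filtration $(\B_t)_{t\ge0}$. Laws of solutions are carried by the Polish space
\[
\U=\Omega\cap L^2_{\rm loc}([0,\infty);\W),
\]
and their convergence always means weak convergence on $\U$. For a signed measure
we set $\|\mu\|=\sup_\Gamma|\mu(\Gamma)|$.

\subsection{Leray-Hopf solutions and monotone solutions}

\begin{definition}\label{d:sol}
A \emph{solution} is an adapted process $u$, on a probability space with a
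filtration $(\F_t)$ satisfying the usual conditions, whose trajectories are
weakly continuous in $H$ and belong to $L^2_{\rm loc}([0,\infty);V)$, and such
that
\[
w_t=u_t-u_0+\int_0^t\bigl(Au+B(u,u)-f\bigr)\,dr
\]
is an $(\F_t)$-Wiener process with covariance $\Q$. Set
\[
D_t=|u_0|^2-|u_t|^2-2\int_0^t|u|_V^2\,dr+2\int_0^t\ps{f}{u}\,dr
+2\int_0^t\ps{u}{dw}+t\Tr\Q .
\]
A time $s$ is \emph{good} for a trajectory if $D_t\ge D_s$, that is \eqref{e:ei},
holds for all $t\ge s$. The solution is \emph{Leray-Hopf} if, almost surely,
$s=0$ and almost every $s>0$ are good. It is \emph{monotone} if, almost surely,
every $s\ge0$ is good.
\end{definition}

Almost surely, for all $t$,
\begin{equation}\label{e:flux}
D_t=2\lim_{n\to\infty}\int_0^t\ps{B(u,u)}{\pi_{2^n}u}\,dr .
\end{equation}
This follows from It\^o's formula for $|\pi_{2^n}u|^2$. The stochastic integrals
converge almost surely and locally uniformly, because the quadratic variation of
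$\int\ps{u-\pi_{2^n}u}{dw}$ is at most $2^{-n}\Tr\Q\int|u|_V^2$. Thus $D_t-D_s$
is a Borel function of the trajectory on $[s,t]$, the same for all solutions.

For a Leray-Hopf solution define
\[
E_t=\esslim_{r\downarrow t}|u_r|^2,\qquad E_{0-}=E_0=|u_0|^2 .
\]
Since $D$ is non-decreasing along good times, the limit exists, and $E$ is the sum
of a continuous function and of a right-continuous non-increasing one. By this
and by weak continuity,
\begin{equation}\label{e:E}
E_{t-}\ge E_t\ge|u_t|^2,\qquad\text{and $t\mapsto E_{t-}$ is upper semi-continuous.}
\end{equation}
It follows that $t$ is good if and only if $E_t=|u_t|^2$, and this happens if and
only if $u$ is right-continuous in $H$ at $t$.

A time $t$ is \emph{regular} if it is good and $u_t\in\W$. A stopping time is
called good, or regular, if it is so almost surely on the event where it is
finite. Almost every time is regular. Hence, for any stopping time $\sigma$, the
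stopping time $\sigma+r$ is regular for almost every $r>0$.

For $y\in\W$ let $\bar u^y\in C([0,T_y);\W)$ be the maximal mild solution starting
at $y$ (see Appendix \ref{s:strong}), and set
\[
p_s(y,\Gamma)=\Pb[\,T_y>s,\ \bar u^y_s\in\Gamma\,].
\]
The next proposition collects classical facts, and the lemma after it is the only
place where non-degeneracy is needed. They are proved in Appendices
\ref{s:weak} and \ref{s:strong}.

\begin{proposition}\label{p:basic}\
\begin{enumerate}
\item Every $x\in H$ is the initial condition of a Leray-Hopf solution.
\item Let $u^n$ be Leray-Hopf solutions whose initial laws converge weakly as
measures on $H$, and let $(\sigma^n_k)_{k\in\N}$ be stopping times for $u^n$. The
laws of $(u^n,(\sigma_k^n)_k)$ are tight on $\U\times[0,\infty]^\N$. If
$(u,(\sigma_k)_k)$ has a limit law, then $u$ is a Leray-Hopf solution for the
augmented filtration generated by $u_{\cdot\wedge t}$ and $(\sigma_k\wedge t)_k$.
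\item A Leray-Hopf solution starting at $y\in\W$ coincides on $[0,T_y)$ with the
mild solution $\bar u^y$ driven by the same Wiener process.
\item Given $0<a<b$ and $\theta>0$ there is $t_0>0$ such that
$\Pb[\sup_{t\le t_0}E_t<b]\ge1-\theta$ for every Leray-Hopf solution with
$|u_0|^2\le a$.
\end{enumerate}
\end{proposition}

\begin{lemma}\label{l:smooth}
Let $\eta>0$.
\begin{enumerate}
\item If $K\subset\W$ is compact, then for all small $s$ and all $y\in K$,
\[
\Pb\bigl[\,T_y>s,\ \textstyle\sup_{t\le s}|\bar u^y_t-y|_\W\le\eta\,\bigr]\ge1-\eta .
\]
\item If $K\subset\W$ is bounded, then for all small $s$ there is $C_s$ such that,
for $y,y'\in K$,
\[
p_s(y,\W)\ge1-\eta,\qquad\|p_s(y,\cdot)-p_s(y',\cdot)\|\le\eta+C_s|y-y'|_\W .
\]
\item If $\mu$ is a finite measure on $\W$, then for all small $s$ we have
$\mu p_s(\W)\ge\mu(\W)-\eta$, and $\limsup_n\|\mu^np_s-\mu p_s\|\le\eta$ for every
sequence of positive measures $\mu^n$ converging weakly to $\mu$ on $\W$.
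\end{enumerate}
\end{lemma}

\subsection{Disintegration and reconstruction}\label{ss:operations}
Let $u$ be a Leray-Hopf solution and $\sigma$ a stopping time. If $\sigma$ is
good, the conditional law of $u_{\sigma+\cdot}$ given $\F_\sigma$ is, almost surely
on $\{\sigma<\infty\}$, the law of a Leray-Hopf solution starting at $u_\sigma$.
This is \emph{disintegration}.

Next let $\sigma$ be arbitrary, and let $(Q_x)$ be a measurable family of laws of
Leray-Hopf solutions, with $Q_x$ starting at $x$. Denote by $u\otimes_\sigma Q$ the
process that follows $u$ up to $\sigma$ and continues with a piece whose
conditional law given $\F_\sigma$ is $Q_{u_\sigma}$. Its filtration is that of $u$
up to $\sigma$, and afterwards it is generated by $\F_\sigma$ and the new piece.
This is a Leray-Hopf solution, and $\sigma$ is good for it. This is
\emph{reconstruction}.

In both statements the property of $w$ is checked as in \cite[Section 6.1]{SV},
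and the energy inequality follows from \eqref{e:flux}. The same operations apply
to pairs made of a solution and a stopping time, through their laws on
$\U\times[0,\infty]$.

All sets of laws below are Borel, since they are defined by countably many
relations between expectations and by Borel properties of trajectories. So a
supremum of a bounded Borel functional over the laws starting at $x$ is
universally measurable in $x$, and it has universally measurable $\ep$-optimal
selections \cite[Propositions 7.47 and 7.50]{BS}. ``Measurable family'' is meant
in this sense. If the sets are compact and depend measurably on $x$, and the
functional is upper semi-continuous, the sets of maximisers have the same
properties and admit Borel selections \cite[Section 12.1]{SV}.

We also use the following facts on predictable times \cite{DM}. A predictable
time $\tau>0$ is the increasing limit of stopping times $\tau_k<\tau$. For a
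bounded c\`adl\`ag super-martingale, $X_{\tau-}\ge\E[X_\tau|\F_{\tau-}]$. The
first time of a predictable set with closed sections is predictable. Finally,
since trajectories in $\Omega$ are continuous, every stopping time of $(\B_t)$ is
predictable, and every predictable time of the augmented filtration agrees almost
surely with a stopping time of $(\B_t)$.

\subsection{The main result}

\begin{theorem}\label{t:main}
Under Assumption \ref{a:noise} there is a Borel family $(P_x)_{x\in H}$ of
probability measures on $\Omega$ with the following properties.
\begin{enumerate}
\item For every $x\in H$, $P_x$ is the law of a monotone solution starting at $x$.
That is, $P_x$-almost surely \eqref{e:ei} holds for all $0\le s\le t$, and the
trajectory is right-continuous in $H$ at every time.
\item For every $x\in H$ and every stopping time $\tau$ of $(\B_t)_{t\ge0}$,
\[
P_x[\,\xi_{\tau+\cdot}\in\cdot\ |\,\B_\tau]=P_{\xi_\tau}
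\qquad P_x\text{-almost surely on }\{\tau<\infty\}.
\]
\item For $t>0$ and bounded Borel $\varphi:H\to\R$, the function
$y\mapsto\E^{P_y}[\varphi(\xi_t)]$ is continuous on $\W$.
\end{enumerate}
Moreover, given $F\in C_b(\W)$, $\alpha>0$ and $\ep>0$, the family can be chosen so
that
\begin{equation}\label{e:nearopt}
\E^{P_x}\int_0^\infty\e^{-\alpha t}F(\xi_t)\,dt
\ge\E\int_0^\infty\e^{-\alpha t}F(u_t)\,dt-\ep
\end{equation}
for every $x\in H$ and every monotone solution $u$ starting at $x$.
\end{theorem}

The value of $\alpha$ plays no role in the proof, and we take $\alpha=1$. We write
\[
J_F(u)=\E\int_0^\infty\e^{-t}F(u_t)\,dt ,
\]
and also $J_F(P)$ if $P$ is the law of $u$.

\section{Stable classes of solutions}\label{s:classes}

\subsection{Classes defined by super-martingales}
Given $v,F\in C_b(\W)$ and a Leray-Hopf solution $u$, the process
\[
X_t=\e^{-t}v(u_t)+\int_0^t\e^{-r}F(u_r)\,dr
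\]
is bounded and is defined for almost every $t$. By Proposition \ref{p:basic}(3) it
is almost surely right-continuous at each regular stopping time.

\begin{definition}
The pair $(v,F)$ is \emph{excessive} for $u$ if, almost surely, $X$ agrees at
almost every time with a c\`adl\`ag super-martingale. For a set $\Vl$ of pairs,
the \emph{class} $\Cl=\Cl_\Vl$ consists of the Leray-Hopf solutions for which all
pairs of $\Vl$ are excessive. We denote by $\Cl(x)$ the set of laws of its members
starting at $x$, and write $u\in\Cl(x)$ for such members too.
\end{definition}

For an excessive pair, $X$ will always denote the c\`adl\`ag version, and $v_t$ is
defined by $X_t=\e^{-t}v_t+\int_0^t\e^{-r}F(u_r)\,dr$. So $v_t$ and $v_{t-}$ are the
essential right and left limits of $v(u_\cdot)$ at $t$. We have
$v_\sigma=v(u_\sigma)$ at regular stopping times, and $\E X_\infty=J_F(u)$.

\begin{lemma}\label{l:class}
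Let $\Cl=\Cl_\Vl$ be a class.
\begin{enumerate}
\item If $u^n\in\Cl$ in Proposition \ref{p:basic}(2), then $u\in\Cl$. The sets
$\Cl(x)$ are compact and convex, and $x\mapsto\Cl(x)$ is upper semi-continuous
on $H$.
\item $\Cl$ is closed under disintegration at good stopping times and under
reconstruction at regular stopping times.
\item Let $u\in\Cl$, $Q_x\in\Cl(x)$, and let $\tau>0$ be predictable. If
$v_{\tau-}\ge\E^{Q_{u_\tau}}[v_0]$ on $\{\tau<\infty\}$ for all $(v,F)\in\Vl$, then
$u\otimes_\tau Q\in\Cl$.
\end{enumerate}
\end{lemma}

\begin{proof}
A pair is excessive if and only if
\begin{equation}\label{e:average}
\E\Bigl[Z\Bigl(\frac1{s'-s}\int_s^{s'}X_r\,dr-\frac1{t'-t}\int_t^{t'}X_r\,dr\Bigr)\Bigr]\ge0
\end{equation}
for all rationals $0\le s<s'\le t<t'$ and all bounded $\F_s$-measurable $Z\ge0$.
Indeed, by right-continuity \eqref{e:average} makes $X$ a super-martingale along
the regular deterministic times, and its right limits give the required version.
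The two averages are bounded continuous functions on $\U$, so (1) follows from
Proposition \ref{p:basic}(2). In the canonical filtration it is enough to check
\eqref{e:average} for countably many $Z$. Together with optional stopping, this
gives the statement on disintegration.

In a reconstruction at a regular time $\sigma$, the super-martingale of $u$
stopped at $\sigma$ is continued by that of the new piece. There is no further
jump, because both use the value $v(u_\sigma)$. This proves (2).

In (3), the process equal to $X_t$ for $t<\tau$ and to $X_{\tau-}$ afterwards is a
super-martingale, being the limit of $X_{t\wedge\tau_k}$. To it one adds a jump at
the predictable time $\tau$, whose conditional mean is non-positive by assumption,
and then the increments of the super-martingale of the new piece.
\end{proof}

\begin{definition}
A class $\Cl$ is \emph{stable} if $\Cl(x)\neq\emptyset$ for all $x\in H$, if it
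contains all monotone solutions, and if it is closed under reconstruction at
predictable times.
\end{definition}

The class $\Cl_\emptyset$ of all Leray-Hopf solutions is stable. At this stage we
do not know that any monotone solution exists.

\subsection{Restarts at collapse times}
Let $0<a<b$. We say that $t$ is an \emph{$(a,b)$-collapse time} if
\[
|u_t|^2\le a\qquad\text{and}\qquad E_{t-}\ge b .
\]
By \eqref{e:E} these times form a predictable set with closed sections, which does
not contain $0$. Every time that is not good is a collapse time for some rational
$a<b$. Let $\Cl^{a,b}$ be the set of members of $\Cl$ for which, almost surely, all
$(a,b)$-collapse times are good.

At a good collapse time $E$ jumps down by at least $b-a$, so for members of
$\Cl^{a,b}$ the collapse times are locally finite. Examining the first collapse
time, then the second, and so on, one sees that the condition is a Borel property
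of the trajectory. Lemma \ref{l:class}(2) clearly holds for $\Cl^{a,b}$ as well.

\begin{lemma}\label{l:restart}
If $\Cl$ is stable and $u\in\Cl$, there is a member of $\Cl^{a,b}$ that coincides
with $u$ up to a strictly positive time. In particular
$\Cl^{a,b}(x)\neq\emptyset$ for all $x\in H$.
\end{lemma}

\begin{proof}
The first collapse time is positive and predictable. Reconstruct there with a
Borel selection of $\Cl$, do the same at the first collapse time of the new piece,
and so on. Each new piece starts with energy at most $a$. By Proposition
\ref{p:basic}(4) it lasts at least a fixed time $t_0$, with conditional
probability at least $\frac12$. So the reconstruction times tend to infinity. The
resulting process agrees up to each of them with a member of $\Cl$, hence it
belongs to $\Cl$. All its collapse times are good.
\end{proof}

\subsection{Value functions}

\begin{lemma}\label{l:value}
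Let $\Cl$ be stable and let $\Dl$ be either $\Cl$ or $\Cl^{a,b}$. Let
$F,g,\Psi\in C_b(\W)$, with $\Psi\ge0$, and put $I_t=\int_0^t(1+\Psi(u_r))\,dr$.
For $y\in\W$ define
\[
v(y)=\sup\E\Bigl[\int_0^\sigma\e^{-I_t}F(u_t)\,dt+\e^{-I_\sigma}g(u_\sigma)\Bigr],
\]
where the supremum is over $u\in\Dl(y)$ and regular stopping times
$\sigma\le\infty$. Then $v\in C_b(\W)$, $v\ge g$, and $(v,F-\Psi v)$ is excessive
for every member of $\Dl$.

Continuity and excessiveness also hold if only $\sigma=\infty$ is allowed. In that
case, if $u$ attains the supremum, then $J_{F-\Psi v}(u)=v(y)$.
\end{lemma}

\begin{proof}
The function $v$ is bounded and universally measurable, and the choice $\sigma=0$
gives $v\ge g$. Let $K\subset\W$ be compact. We claim that
\begin{equation}\label{e:almostharm}
\lim_{s\to0}\ \sup_{y\in K}\Bigl|v(y)-\int v\,dp_s(y,\cdot)\Bigr|=0 .
\end{equation}
On $\{T_y>s\}$ the time $s$ is regular. Reconstruction at that time with nearly
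optimal pairs gives $v(y)\ge\int v\,dp_s(y,\cdot)-o(1)$. For the opposite
inequality take any $(u,\sigma)$ and restrict to the event in Lemma
\ref{l:smooth}(1). Where $\sigma\ge s$, disintegration bounds the conditional
payoff by $v(u_s)+o(1)$. Where $\sigma<s$, the payoff is at most
$g(u_s)+o(1)\le v(u_s)+o(1)$, by continuity of $g$ at the points of $K$. This
proves \eqref{e:almostharm}. By Lemma \ref{l:smooth}(2), $v$ is continuous on every
compact set, hence on $\W$.

Let $u\in\Dl$ and $Z_t=\e^{-I_t}v(u_t)+\int_0^t\e^{-I_r}F(u_r)\,dr$. Let $s<t$ be
regular deterministic times. Disintegrate at $s$, and reconstruct at $t$ with nearly
optimal pairs. The result competes in the definition of $v(u_s)$, so
$Z_s\ge\E[Z_t|\F_s]$. Hence $Z$ agrees at almost every time with a c\`adl\`ag
super-martingale. The process $X$ of the pair $(v,F-\Psi v)$ satisfies
$dX_t=\e^{I_t-t}\,dZ_t$, so the pair is excessive.

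Allowing only $\sigma=\infty$ gives the same $v$ as the choice $g\equiv-\sup|F|$.
If $u$ attains the supremum then $\E Z_\infty=Z_0$. So $Z$ and $X$ are martingales,
and $\E X_\infty=v(y)$.
\end{proof}

\subsection{A minimal class}

\begin{theorem}\label{t:class}
There is a stable class $\Cl$ such that, for all $0<a<b$, $F\in C_b(\W)$ and
$y\in\W$,
\[
\sup_{u\in\Cl^{a,b}(y)}J_F(u)=\max_{u\in\Cl(y)}J_F(u).
\]
\end{theorem}

The proof depends on the following lemma.

\begin{lemma}\label{l:key}
Let $\Cl$ be stable and $\Dl=\Cl^{a,b}$. Let $\Vl'$ be the set of all pairs that are
excessive for every member of $\Dl$. Then $\Cl'=\Cl_{\Vl'}$ is stable.
\end{lemma}

\begin{proof}
We have $\Dl\subset\Cl'\subset\Cl$, and $\Dl$ contains all monotone solutions. By
Lemma \ref{l:restart}, only reconstruction at predictable times has to be checked.
Fix $(v,F)\in\Vl'$ and set
\[
\bar v(x)=\sup_{u\in\Dl(x)}\E[v_0],\qquad x\in H .
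\]
The variable $v_0$ depends only on the germ of the trajectory at time $0$. So Lemma
\ref{l:restart} gives $\E[v_0]\le\bar v(x)$ for all $u\in\Cl'(x)$. By Lemma
\ref{l:class}(3) it is then enough to prove that
\begin{equation}\label{e:key}
v_{\tau-}\ge\bar v(u_\tau)
\end{equation}
for $u\in\Cl'$ and bounded predictable $\tau>0$. Let $\tau_k<\tau$ increase to
$\tau$. Fix $j\ge1$, an event $\Lambda\in\F_{\tau_j}$ of positive probability, and
$\ep>0$.

\step{1} \emph{Regular times approaching $\tau$.} Put $\sigma_{j-1}=0$ and, for
$k\ge j$,
\[
\rho_k=(\tau_k\vee\sigma_{k-1})+s_k',\qquad\sigma_k=\rho_k+s_k .
\]
The numbers $s_k',s_k\in(0,2^{-k})$ are chosen in this order, so that $\rho_k$ and
$\sigma_k$ are regular and $\Pb[\sigma_{k-1}<\tau\le\sigma_k]\le\ep2^{-k}$. A further
smallness condition on $s_k$, which depends only on the earlier choices, is imposed
in Step 2. The limit $\sigma_\infty$ of the $\sigma_k$ is finite, and
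$\Pb[\sigma_\infty\ne\tau]\le\ep$. Define
\[
\mu_k=\E[\uno_\Lambda\e^{-\rho_k}\delta_{u_{\rho_k}}],\qquad
\nu_k=\E[\uno_\Lambda\e^{-\sigma_k}\delta_{u_{\sigma_k}}],\qquad
r_k=\E\Bigl[\uno_\Lambda\int_{\sigma_k}^{\sigma_{k+1}}\e^{-t}F(u_t)\,dt\Bigr].
\]
The definition of $\nu_k$ is used for $k=\infty$ too.

\step{2} \emph{Imitation of one piece.} Call \emph{strategy} a measurable family,
indexed by $y\in\W$, of pairs $(\tilde u,\tilde\sigma)$ with $\tilde u\in\Dl(y)$ and
$\tilde\sigma$ a regular stopping time. A strategy has a sub-Markov kernel and a
reward,
\[
K(y,\cdot)=\E[\e^{-\tilde\sigma}\delta_{\tilde u_{\tilde\sigma}}],\qquad
R(y)=\E\int_0^{\tilde\sigma}\e^{-t}F(\tilde u_t)\,dt .
\]
We claim that, if $s_{k+1}$ is small enough, there is a strategy with
$\tilde\sigma>0$ whose kernel $K_k$ and reward $R_k$ satisfy
\begin{equation}\label{e:piece}
\|\nu_kK_k-\nu_{k+1}\|+\Bigl|\int R_k\,d\nu_k-r_k\Bigr|\le\ep2^{-k}.
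\end{equation}

The set $\Sigma$ of all pairs $(\nu_kK,\int R\,d\nu_k)$ given by strategies is
convex, because strategies can be mixed at time zero. Let $g\in C_b(\W)$ and
$\theta\in\R$. Let $\hat g$ be the value function of Lemma \ref{l:value} for $\Dl$,
with running reward $\theta F$, final reward $g$ and $\Psi=0$. Then
\[
\sup_{(\mu,r)\in\Sigma}\Bigl(\int g\,d\mu+\theta r\Bigr)=\int\hat g\,d\nu_k .
\]
The pair $(\hat g,\theta F)$ belongs to $\Vl'$, so it is excessive for $u$. Optional
stopping between $\sigma_k$ and $\rho_{k+1}$, together with $\hat g\ge g$, gives
\[
\int\hat g\,d\nu_k\ge\int g\,d\mu_{k+1}+\theta r_k' ,
\]
where $r_k'$ is defined as $r_k$ with $\rho_{k+1}$ in place of $\sigma_{k+1}$. By the
Hahn-Banach theorem, $(\mu_{k+1},r_k')$ lies in the weak closure of $\Sigma$. The
weak topology is metrisable on positive measures, so there are
$(\mu^n,r^n)\in\Sigma$ converging to it.

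Let $\eta>0$, and let $s=s_{k+1}\le\eta$ be so small that Lemma \ref{l:smooth}(3)
holds for $\mu_{k+1}$ and $\eta$. By Proposition \ref{p:basic}(3),
\[
\|\nu_{k+1}-\e^{-s}\mu_{k+1}p_s\|\le\eta,\qquad|r_k-r_k'|\le\eta\sup|F| .
\]
Modify the strategy which gives $(\mu^n,r^n)$ as follows. Stop at $\tilde\sigma+s$ if
the mild solution issued from $\tilde u_{\tilde\sigma}$ survives for a time $s$, and
never stop otherwise. The measure $\mu^n$ is then replaced by $\e^{-s}\mu^np_s$. For
large $n$ this is within $2\eta$ of $\e^{-s}\mu_{k+1}p_s$, and the reward has changed
by at most $5\eta\sup|F|$. Choosing $\eta$ small and $n$ large we get
\eqref{e:piece}.

\step{3} \emph{Concatenation of all pieces.} Start with a law proportional to $\nu_j$
and run the strategies of Step 2, with indices $j,j+1,\dots$, one after the other.
Let $\tilde\sigma_j=0,\tilde\sigma_{j+1},\dots$ be the times at which they begin.
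These increase strictly as long as they are finite, so their limit
$\tilde\sigma_\infty$ is predictable.

If we use only the first $n$ strategies and let the last piece run for ever, we obtain
a member of $\Dl$. Let $n\to\infty$ and apply Lemma \ref{l:class}(1) to these members
and their stopping times. Since $(\omega,\sigma)\mapsto\omega_{\cdot\wedge\sigma}$ is
continuous from $\Omega\times[0,\infty]$ to $\Omega$, we find a member of $\Cl$ that
realises the infinite concatenation on $[0,\tilde\sigma_\infty)$.

Reconstruct it at $\tilde\sigma_\infty$ with a family in $\Dl$ that is $\ep$-optimal for
$\bar v$, and call the result $\tilde u$. It belongs to $\Cl$, because $\Cl$ is
stable. Its collapse times before and after $\tilde\sigma_\infty$ are good by
construction, and $\tilde\sigma_\infty$ itself is good. Hence $\tilde u\in\Dl$, and
$(v,F)$ is excessive for $\tilde u$.

For $j\le k\le\infty$ let
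$\tilde\nu_k=\nu_j(\W)\,\E[\e^{-\tilde\sigma_k}\delta_{\tilde u_{\tilde\sigma_k}}]$. For
finite $k$ we have $\tilde\nu_k=\nu_jK_j\cdots K_{k-1}$. Optional stopping at
$\tilde\sigma_\infty$ gives
\begin{equation}\label{e:shadow}
\int v\,d\nu_j\ge\sum_{k\ge j}\int R_k\,d\tilde\nu_k+\int\bar v\,d\tilde\nu_\infty-\ep .
\end{equation}

\step{4} \emph{Summation of the errors.} We have
\[
\tilde\nu_k-\nu_k=\sum_{i=j}^{k-1}(\nu_iK_i-\nu_{i+1})K_{i+1}\cdots K_{k-1},
\]
so $\|\tilde\nu_k-\nu_k\|\le\ep$ by \eqref{e:piece}. As measures on $D(A)'$, $\tilde\nu_k$
and $\nu_k$ converge weakly to $\tilde\nu_\infty$ and $\nu_\infty$. Therefore
$\|\tilde\nu_\infty-\nu_\infty\|\le\ep$.

Each function $\sum_{k=i+1}^nK_{i+1}\cdots K_{k-1}R_k$ is an expected discounted integral
of $F$, so it is bounded by $\sup|F|$. The same identity and \eqref{e:piece} then give
\[
\Bigl|\sum_{k\ge j}\int R_k\,d\tilde\nu_k-\sum_{k\ge j}r_k\Bigr|\le(1+2\sup|F|)\,\ep .
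\]
Let $X$ be the super-martingale of $(v,F)$ for $u$, and put
$Y=\int_0^\tau\e^{-t}F(u_t)\,dt+\e^{-\tau}\bar v(u_\tau)$. Insert these estimates in
\eqref{e:shadow} and recall that $\Pb[\sigma_\infty\neq\tau]\le\ep$. We obtain
\[
\E[\uno_\Lambda X_{\tau_j}]\ge\E[\uno_\Lambda X_{\sigma_j}]\ge\E[\uno_\Lambda Y]-C\ep ,
\]
where $C$ depends only on $\sup|v|$ and $\sup|F|$. Since $\ep$ and $\Lambda$ are
arbitrary, $X_{\tau_j}\ge\E[Y|\F_{\tau_j}]$. The variable $Y$ is $\F_{\tau-}$-measurable,
by weak continuity of $u$. Letting $j\to\infty$ we find $X_{\tau-}\ge Y$, which is
\eqref{e:key}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:class}]
Order by inclusion the sets $\Vl$ for which $\Cl_\Vl$ is stable. The union of a chain
defines the intersection of the corresponding classes. This intersection is non-empty
at each $x$ by compactness, and it inherits the other two conditions of stability. By
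Zorn's lemma there is a maximal $\Vl$. Let $\Cl=\Cl_\Vl$.

Given $a<b$, the set $\Vl'$ of Lemma \ref{l:key} contains $\Vl$, so it equals $\Vl$. Let
$v(y)=\sup_{\Cl^{a,b}(y)}J_F$. By Lemma \ref{l:value}, $(v,F)\in\Vl'=\Vl$. Hence
$J_F(u)=\E X_\infty\le v(y)$ for every $u\in\Cl(y)$.
\end{proof}

\section{Penalisation of rebounds}\label{s:perturb}

From now on $\Cl$ is the class of Theorem \ref{t:class}, and
\[
U_F(x)=\max_{u\in\Cl(x)}J_F(u),\qquad x\in H .
\]
The function $U_F$ is upper semi-continuous on $H$. By Lemma \ref{l:value} it is
continuous on $\W$, and $(U_F,F)$ is excessive for all members of $\Cl$.

For $0<a<b$ and an integer $n\ge1$, let $\mathcal R(a,b,n)$ be the set of
$\omega\in\U$ for which there is $s\le n$ such that
\[
|\omega_s|^2\le a\qquad\text{and}\qquad
|\omega_t|^2\ge b\ \text{ for almost every }t\in[0,s+\tfrac1n].
\]
This set is closed in $\U$.

\begin{proposition}\label{p:perturb}
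Let $F\in C_b(\W)$, $y\in\W$, $\mathcal R=\mathcal R(a,b,n)$ and $\ep\in(0,1)$. There are
$F'\in C_b(\W)$ and $\delta>0$ such that
\begin{enumerate}
\item $F'\le F+\ep$ on $\W$, and $U_{F'}\ge U_F-\ep$ on $H$;
\item $P[\mathcal R]\le\ep$ for every $P\in\Cl(y)$ with $J_{F'}(P)\ge U_{F'}(y)-\delta$.
\end{enumerate}
\end{proposition}

We shall use a penalty and a smaller bonus. The penalty keeps optimal solutions away
from those collapses after which a rebound would be noticeably better than a restart.
The bonus is paid when the energy is low, and at the remaining collapses it makes the
restart the better choice.

\begin{proof}
It is enough to have $U_{F'}\ge U_F-\ep$ on $\W$. Indeed, let $u\in\Cl(x)$ maximise $J_F$
and let $t$ be a regular deterministic time. Disintegration and reconstruction at $t$
give
\[
U_F(x)\le\E[\e^{-t}U_F(u_t)]+O(t),\qquad U_{F'}(x)\ge\E[\e^{-t}U_{F'}(u_t)]-O(t),
\]
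and we let $t\to0$. Since $\Cl(y)$ is compact and $\mathcal R$ is closed, it is also
enough to have $P[\mathcal R]<\ep$ for the maximisers of $J_{F'}$ in $\Cl(y)$. We may
assume $|y|^2\ge b$, because otherwise $\mathcal R$ is negligible for all members of
$\Cl(y)$.

Write $U=U_F$. For a member of $\Cl$, let $X$ be the super-martingale of $(U,F)$, and
let $U_t$ be the associated c\`adl\`ag version of $U(u_t)$. Put $b'=\frac12(a+b)$ and
$H_a=\{x\in H:|x|^2\le a\}$, a compact subset of $D(A)'$.

\step{1} \emph{Constants.} Choose $M\ge1$ and then $\theta>0$ such that
\begin{equation}\label{e:constants}
\frac{3\e^n}{M}\le\frac\ep4,\qquad\frac{\e^n(2+M)\theta}{1-\e^{-1/n}}\le\frac\ep4 .
\end{equation}
Let $\vartheta^+,\vartheta^-$ be standard exponential variables, independent of each
other and of the solution. We include them in $\F_0$. By Proposition \ref{p:basic}(4)
there is $\lambda\ge1$ such that every Leray-Hopf solution starting in $H_a$ satisfies
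\begin{equation}\label{e:lambda}
\E\bigl[\e^{-\vartheta^+/\lambda}\,
\uno\{E_t<b'\text{ for all }t\le2\vartheta^+/\lambda\}\bigr]\ge1-\theta .
\end{equation}
Finally choose $c>0$ with $\lambda(1+M)c\le\ep$, and $T$ with $\e^{-T}\le\frac1{4M}$.

\step{2} \emph{The penalised region.} We construct $u^0\in\Cl(y)$ and an open set
$G\subset\{z\in\W:|z|^2>b'\}$ with the following properties.
\begin{itemize}
\item[(G1)] $J_F(u^0)\ge U(y)-c$. With probability at least $1-\frac3{4M}$ we have
$u^0_t\notin G$ for almost every $t\le T$.
\item[(G2)] For $u\in\Cl$ the following holds almost surely. If $s>0$, $u_s\in H_a$, and
for almost every $t<s$ we have $|u_t|^2\ge b$ and $u_t\notin G$, then
$U_{s-}\le U(u_s)+c\theta$.
\end{itemize}

By Theorem \ref{t:class} there is $u^0\in\Cl^{a,b'}(y)$ with $J_F(u^0)\ge U(y)-\delta_0$,
where $\delta_0=c\theta\e^{-T}/(4M)\le c$. Let $\tau$ be its first $(a,b')$-collapse time at
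which $U_{\tau-}>U(u^0_\tau)+c\theta$. This time is predictable and good. By
disintegration,
\[
J_F(u^0)\le\E\Bigl[\int_0^\tau\e^{-t}F(u^0_t)\,dt+\e^{-\tau}U(u^0_\tau)\Bigr]
\le\E X_{\tau-}-c\theta\,\E\e^{-\tau}\le U(y)-c\theta\,\E\e^{-\tau}.
\]
So $\Pb[\tau\le T]\le\frac1{4M}$. There are finitely many collapse times in $[0,T]$. By
inner regularity we can therefore find a non-empty set
\[
\mathcal K\subset\{(x,r)\in H_a\times\R:\ r\le U(x)+c\theta\},
\]
compact in $D(A)'\times\R$, and an event $\Lambda_0$ of probability at least
$1-\frac2{4M}$, on which $(u^0_t,U_{t-})\in\mathcal K$ for all collapse times $t\le T$.
Define two continuous functions on $\W$,
\[
d_1(z)=\dist_{D(A)'}(z,H_a),\qquad
d_2(z)=\dist_{D(A)'\times\R}\bigl((z,U(z)),\mathcal K\bigr).
\]
Let $N(r)$ be the essential supremum of $d_2(u^0_t)$ over the times $t\le T$ with
$|u^0_t|^2>b'$ and $d_1(u^0_t)<r$. It is zero if these times form a null set.

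We claim that on $\Lambda_0$, $N(r)\to0$ as $r\to0$. Consider times $t_i\to t$ in $[0,T]$ with
$|u^0_{t_i}|^2>b'$, $d_1(u^0_{t_i})\to0$ and $U(u^0_{t_i})=U_{t_i}$. Then $u^0_t\in H_a$, and
$E_{t-}\ge b'$ by \eqref{e:E}. So $t$ is a collapse time. It is good, hence $E_t\le a$, and
right-continuity of $E$ forces $t_i<t$ for large $i$. Thus $(u^0_{t_i},U_{t_i})$ converges to
$(u^0_t,U_{t-})\in\mathcal K$, which proves the claim.

Choose $r_m>0$ such that $\Pb[\Lambda_0,\ N(r_m)>\frac1m]\le2^{-m}/(4M)$, and set
\[
G=\bigcup_{m\ge1}\bigl\{z\in\W:\ |z|^2>b',\ d_1(z)<r_m,\ d_2(z)>\tfrac1m\bigr\}.
\]
Then (G1) holds. In the situation of (G2) we have $d_1(u_t)\to0$ as $t\uparrow s$, so
$d_2(u_t)\to0$ along a set of full measure. Hence $(u_s,U_{s-})\in\mathcal K$, and (G2)
follows.

\step{3} \emph{The perturbed rewards.} Let $\psi,\chi:\W\to[0,1]$ be continuous, with
$\{\psi>0\}=G$, $\chi(z)=1$ for $|z|^2\le b'$, and $\chi(z)=0$ for $|z|^2\ge b$. For
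$L\in(0,\infty]$ define the stopping times
\[
S^+=\inf\Bigl\{t:\int_0^t\chi(u_r)\,dr>\frac{\vartheta^+}\lambda\Bigr\},\qquad
S^-_L=\inf\Bigl\{t:\int_0^t\psi(u_r)\,dr>\frac{\vartheta^-}L\Bigr\},
\]
and $S_L=S^+\wedge S_L^-$. Set
\[
\J_L(u)=\E\bigl[X_{S_L}+\e^{-S_L}\bigl(c\,\uno_{\{S^+<S_L^-\}}
-Mc\,\uno_{\{S_L^-<S^+\}}\bigr)\bigr].
\]
As $L\to\infty$, $S_L^-$ decreases to $S^-_\infty$. The process $X$ is right-continuous, and
the event $\{S^+=S^-_\infty<\infty\}$ is negligible. Hence $\J_L(u)\to\J_\infty(u)$ for each
$u\in\Cl$.

For finite $L$, integrating out $\vartheta^\pm$ gives
$\J_L(u)=\E\int_0^\infty\e^{-I^L_t}\Phi_L(u_t)\,dt$, where
\begin{gather*}
\Psi_L=\lambda\chi+L\psi,\qquad I^L_t=\int_0^t(1+\Psi_L(u_r))\,dr,\\
\Phi_L=F+\lambda\chi\,(U+c)+L\psi\,(U-Mc).
\end{gather*}
In particular $\J_L$ is continuous in the law of $u$. For $z\in\W$ let
$v_L(z)=\max_{\Cl(z)}\J_L$. Since $J_F(u)\le\E X_{S_L}\le U(z)$ for $u\in\Cl(z)$, we have
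\[
U-Mc\le v_L\le U+c .
\]
Define
\[
F_L=\Phi_L-\Psi_Lv_L=F+\lambda\chi\,(U+c-v_L)+L\psi\,(U-Mc-v_L).
\]
By Lemma \ref{l:value}, $F_L\in C_b(\W)$, the pair $(v_L,F_L)$ is excessive for the members of
$\Cl$, and $U_{F_L}=v_L$ on $\W$. By the choice of $c$ we have $F_L\le F+\ep$ and
$U_{F_L}\ge U-\ep$ on $\W$. So each $F_L$ satisfies (1).

Suppose, by contradiction, that for every integer $L$ there is a maximiser $P_L$ of $J_{F_L}$
in $\Cl(y)$ with $P_L[\mathcal R]\ge\ep$. Along a subsequence $P_L$ converges to the law of some
$u^*\in\Cl(y)$, and
\begin{equation}\label{e:absurd}
\Pb[u^*\in\mathcal R]\ge\ep .
\end{equation}

\step{4} \emph{$u^*$ maximises $\J_\infty$ in $\Cl(y)$.} Under $P_L$ the super-martingale of
$(v_L,F_L)$ is a martingale. Stop it at $S_{\ell}$, with $\ell\le L$. Since
\[
F_L+\Psi_\ell v_L=\Phi_\ell+(L-\ell)\,\psi\,(U-Mc-v_L)\le\Phi_\ell ,
\]
we find
\[
v_L(y)=\E^{P_L}\int_0^\infty\e^{-I^\ell_t}(F_L+\Psi_\ell v_L)(\xi_t)\,dt\le\J_\ell(P_L).
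\]
Hence $\J_L(u)\le\J_\ell(P_L)$ for every $u\in\Cl(y)$. Letting first $L\to\infty$ and then
$\ell\to\infty$, we get $\J_\infty(u)\le\J_\infty(u^*)$.

\step{5} \emph{Two comparisons.} Let $\tau>0$ be the first time at which $u^*$ is in $H_a$. It is
predictable. Consider the event
\[
\Lambda=\{\tau\le n,\ \text{and for almost every $t<\tau$, }|u^*_t|^2\ge b
\text{ and }u^*_t\notin G\},
\]
which belongs to $\F_{\tau-}$. We write $\mathcal R$ also for the event $\{u^*\in\mathcal R\}$. On
$\mathcal R$ we have $\tau\le n$ and $S^+\ge\tau+\frac1n$.

We first compare $u^*$ with $u^0$. On $\mathcal R\setminus\Lambda$ we have $S^-_\infty<\tau<S^+$, so
\[
\J_\infty(u^*)\le U(y)+c-Mc\,\e^{-n}\,\Pb[\mathcal R\setminus\Lambda].
\]
For $u^0$, (G1) gives $\E\e^{-S^-_\infty}\le\frac1M$. Hence
$\J_\infty(u^0)\ge J_F(u^0)-c\ge U(y)-2c$. By Step 4 and \eqref{e:constants},
\begin{equation}\label{e:first}
\Pb[\mathcal R\setminus\Lambda]\le\frac{3\e^n}M\le\frac\ep4 .
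\end{equation}

Next let $u^\sharp$ be obtained from $u^*$ by reconstruction at time $\tau$, on the event $\Lambda$
only, with a family of maximisers of $J_F$. By stability, $u^\sharp\in\Cl(y)$. Outside $\Lambda$ the
two solutions have the same payoff, and on $\Lambda$ we have $S_\infty\ge\tau$ for both. Put
\[
Y=\int_0^\tau\e^{-t}F(u^*_t)\,dt+\e^{-\tau}U(u^*_\tau).
\]
For $u^*$, optional stopping and (G2) give
$\E[\uno_\Lambda X_{S_\infty}]\le\E[\uno_\Lambda X_{\tau-}]\le\E[\uno_\Lambda(Y+c\theta\e^{-\tau})]$.
On $\mathcal R$ the bonus is delayed by at least $\frac1n$. So the contribution of $\Lambda$ to
$\J_\infty(u^*)$ is at most
\[
\E\bigl[\uno_\Lambda\bigl(Y+c\,\e^{-\tau}(1+\theta-(1-\e^{-1/n})\uno_{\mathcal R})\bigr)\bigr].
\]
For $u^\sharp$ we have
$\E[\uno_\Lambda X_{S_\infty}]\ge\E[\uno_\Lambda X_\infty]=\E[\uno_\Lambda Y]$. On the event in
\eqref{e:lambda} for the new piece, $S^+=\tau+\vartheta^+/\lambda<S^-_\infty$. So the contribution of
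$\Lambda$ to $\J_\infty(u^\sharp)$ is at least
\[
\E\bigl[\uno_\Lambda\bigl(Y+c\,\e^{-\tau}(1-\theta-M\theta)\bigr)\bigr].
\]
By Step 4, $\e^{-n}(1-\e^{-1/n})\,\Pb[\mathcal R\cap\Lambda]\le(2+M)\theta$. Hence
$\Pb[\mathcal R\cap\Lambda]\le\frac\ep4$. Together with \eqref{e:first}, this contradicts
\eqref{e:absurd}.
\end{proof}

\section{Strong Markov selection for the 3D Navier-Stokes equations}\label{s:selection}

In this section we prove Theorem \ref{t:main}. Fix $F\in C_b(\W)$, $\ep\in(0,1)$ and a countable dense
set $\W_0\subset\W$.

\begin{lemma}\label{l:limit}
There is an upper semi-continuous $F_\infty:\W\to[-\infty,\infty)$, bounded from above, with the
following properties. For every $x\in H$ the maximum $U_\infty(x)$ of $J_{F_\infty}$ over $\Cl(x)$ is
finite, and the set $\Ml(x)$ of maximisers is compact and convex. Moreover,
\begin{enumerate}
\item $J_F(P)\ge U_F(x)-\ep$ for all $x\in H$ and $P\in\Ml(x)$;
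\item $P[\mathcal R(a,b,n)]=0$ for all $y\in\W_0$, $P\in\Ml(y)$, rational $0<a<b$ and $n\ge1$.
\end{enumerate}
\end{lemma}

\begin{proof}
List the quadruples $(y,a,b,n)$ of (2) so that each appears infinitely often. Put $F_0=F$ and
$\ep_1=\frac\ep4$. Let $F_j$ and $\delta_j$ be given by Proposition \ref{p:perturb}, applied to
$F_{j-1}$, the $j$-th quadruple and $\ep_j$. Then put
$\ep_{j+1}=\min(\frac12\ep_j,\frac14\delta_j)$. The tails $t_j=\sum_{i>j}\ep_i$ satisfy $2t_0\le\ep$,
and $2t_j\le\delta_j$ for $j\ge1$.

The functions $F_j+t_j$ decrease to a limit $F_\infty$. The continuous affine functionals
$J_{F_j}+t_j$ decrease to $J_{F_\infty}$, so their maxima over the compact set $\Cl(x)$ converge to
$U_\infty(x)$. Hence $U_\infty\ge U_{F_j}-t_j$ for every $j$. For $P\in\Ml(x)$ it follows that
\[
J_{F_j}(P)\ge J_{F_\infty}(P)-t_j\ge U_{F_j}(x)-2t_j .
\]
With $j=0$ this is (1). With $j\ge1$ it gives $P[\mathcal R(a,b,n)]\le\ep_j$ for the $j$-th quadruple,
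and (2) follows.
\end{proof}

\begin{lemma}\label{l:dp}
Let $u\in\Ml(x)$, and let $\sigma$ be a stopping time that is either regular, or predictable and good.
Then the conditional law of $u_{\sigma+\cdot}$ given $\F_\sigma$ lies in $\Ml(u_\sigma)$, almost surely on
$\{\sigma<\infty\}$. Moreover $u\otimes_\sigma Q\in\Ml(x)$ for every measurable family with
$Q_z\in\Ml(z)$.
\end{lemma}

\begin{proof}
The conditional law $P^\omega$ lies in $\Cl(u_\sigma)$, and $u\otimes_\sigma Q\in\Cl(x)$. Therefore
\[
0\ge J_{F_\infty}(u\otimes_\sigma Q)-J_{F_\infty}(u)
=\E\bigl[\e^{-\sigma}\bigl(U_\infty(u_\sigma)-J_{F_\infty}(P^\omega)\bigr)\bigr].
\]
The integrand is non-negative, so it vanishes. Both statements follow.
\end{proof}

\begin{lemma}\label{l:monotone}
For every $x\in H$, every $u\in\Ml(x)$ is monotone.
\end{lemma}

\begin{proof}
Suppose that, with positive probability, some time $s>0$ is not good. At such a time
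$E_{s-}\ge E_s>|u_s|^2$. So there are rationals $0<a<b$ and an integer $n$ such that, with positive
probability, some $s\ge\frac1n$ satisfies $|u_s|^2\le a$ and $E\ge b$ on $[s-\frac1n,s+\frac1n]$. In that
case $u_{t+\cdot}\in\mathcal R=\mathcal R(a,b,n)$ for all $t\in[s-\frac1n,s]$.

By Fubini's theorem there is a regular deterministic time $t$ with $\Pb[u_{t+\cdot}\in\mathcal R]>0$. Put
$q(z)=\max_{P\in\Ml(z)}P[\mathcal R]$. By Lemma \ref{l:dp}, $q(y)>0$ for some $y\in\W$, and necessarily
$|y|^2\ge b$.

Let $y_i\in\W_0$ converge to $y$ in $\W$, and put $b'=\frac12(a+b)$ and $\eta=\frac15q(y)$. By Lemma
\ref{l:smooth} we can choose $r\in(0,1)$ and then $y'=y_i$ such that
\begin{gather*}
\Pb[T_y>r]\ge1-\eta,\qquad\|p_r(y,\cdot)-p_r(y',\cdot)\|\le2\eta,\\
\Pb\bigl[T_{y'}>r,\ |\bar u^{y'}_t|^2\ge b'\text{ for all }t\le r\bigr]\ge1-\eta .
\end{gather*}
A trajectory in $\mathcal R$ is discontinuous in $H$ at the time $s$ in the definition of $\mathcal R$. So
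if it starts at $y$ and $T_y>r$, then $s>r$, and its shift by $r$ is still in $\mathcal R$. By Lemma
\ref{l:dp}, $\int q\,dp_r(y,\cdot)\ge4\eta$. Hence $\int q\,dp_r(y',\cdot)\ge2\eta$.

Take any member of $\Ml(y')$ and reconstruct it at time $r$, on $\{T_{y'}>r\}$, with a family attaining $q$.
By Lemma \ref{l:dp} the result is in $\Ml(y')$. It belongs to $\mathcal R(a,b',n+1)$ with probability at least
$\eta$, in contradiction with Lemma \ref{l:limit}(2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
By Lemma \ref{l:monotone}, every stopping time is good for the members of $\Ml$. So both conclusions of Lemma
\ref{l:dp} hold at every predictable time, in particular at every stopping time of $(\B_t)$.

We can now apply Krylov's procedure. Let $(\alpha_k,\varphi_k)_{k\ge1}$ enumerate the pairs made of a positive
rational and of an element of a countable subset of $C_b(D(A)')$ that separates measures. Put $\Ml_0=\Ml$, and let
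$\Ml_k(x)$ be the set of maximisers in $\Ml_{k-1}(x)$ of
\[
P\mapsto\E^P\int_0^\infty\e^{-\alpha_kt}\varphi_k(\xi_t)\,dt .
\]
These sets are non-empty and compact, and they depend on $x$ in a Borel way. The computation in the proof of
Lemma \ref{l:dp} shows, by induction, that each $\Ml_k$ is closed under disintegration and reconstruction at
predictable times. Hence $\Ml_\infty(x)=\bigcap_k\Ml_k(x)$ is non-empty, and $\Ml_\infty$ is closed under
disintegration at those times.

By uniqueness of the Laplace transform, all elements of $\Ml_\infty(x)$ have the same one-time marginals.
Disintegration at deterministic times then shows that they have the same finite-dimensional marginals. So
$\Ml_\infty(x)$ has a single element $P_x$, and $x\mapsto P_x$ is Borel.

Property (1) is Lemma \ref{l:monotone}, and (2) is the disintegration property of $\Ml_\infty$. For (3), let $s<t$
and $\phi(z)=\E^{P_z}[\varphi(\xi_{t-s})]$. By the Markov property and Proposition \ref{p:basic}(3),
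\[
\Bigl|\E^{P_y}[\varphi(\xi_t)]-\int\phi\,dp_s(y,\cdot)\Bigr|\le\sup|\varphi|\,\bigl(1-p_s(y,\W)\bigr),
\]
and continuity follows from Lemma \ref{l:smooth}(2). Finally, \eqref{e:nearopt} is Lemma \ref{l:limit}(1), because
$\Cl$ contains all monotone solutions.
\end{proof}

\section{Some consequences of the strong Markov property}\label{s:consequences}

Call \emph{strong Markov selection} a Borel family $(P_x)_{x\in H}$ of laws of Leray-Hopf solutions, with $P_x$
starting at $x$, which has property (2) of Theorem \ref{t:main}. We first note that such a family cannot be
obtained without removing all rebounds.

\begin{proposition}\label{p:converse}
Every strong Markov selection consists of monotone solutions.
\end{proposition}

\begin{proof}
Time $0$ is good for every $P_x$, so by the strong Markov property every predictable time is good. In particular
the first $(a,b)$-collapse time is good. It is therefore isolated, the next one is again predictable, and so on.
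Good collapse times do not accumulate, so all $(a,b)$-collapse times are good. Now let $a<b$ range over the positive
rationals.
\end{proof}

\subsection{A condition for well-posedness}
The set of monotone solutions is not known to be compact. Nevertheless the analogue of \cite[Theorem 12.2.4]{SV}
holds for it.

\begin{corollary}
Monotone solutions are unique in law for every $x\in H$ if and only if there is only one strong Markov selection.
\end{corollary}

\begin{proof}
One implication follows from Proposition \ref{p:converse}. Conversely, let $(P_x)$ be the only strong Markov
selection. Then \eqref{e:nearopt} holds for it with every $\alpha$, every $\ep$, and both $F$ and $-F$. So each
monotone solution starting at $x$ has the one-time marginals of $P_x$. Monotone solutions can be disintegrated at
every time, hence all finite-dimensional marginals agree.
\end{proof}

\subsection{Stationary solutions}

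\begin{corollary}
There is a stationary monotone solution.
\end{corollary}

\begin{proof}
By the energy inequality, $\E^{P_0}\int_0^T|\xi_t|_V^2\,dt\le T(|f|_{V'}^2+\Tr\Q)$. So the averages over $[0,T]$ of
the marginals of $P_0$ are tight on $\W$. By Theorem \ref{t:main}(3), any limit point $\mu$ as $T\to\infty$ is
invariant. The measure $\int P_x\,\mu(dx)$ is the required law.
\end{proof}

\begin{remark}
For a monotone solution, $|u|^2$ is a c\`adl\`ag semi-martingale and $D$ is non-decreasing. When $f=0$, It\^o's
formula for the powers of $|u|^2$ shows that the processes in conditions [MP3] and [MP4] of \cite[Definition 3.3]{FR}
are true super-martingales. Thus $(P_x)_{x\in H}$ is a selection for the martingale problem of \cite{FR}, and it has
no exceptional times for any $x\in H$.
\end{remark}

\appendix

\section{Basic facts on Leray-Hopf solutions}\label{s:weak}

\begin{proof}[Proof of Proposition \ref{p:basic}]
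The energy inequality from time $0$ gives
\[
E_t+\int_0^t|u|_V^2\,dr\le|u_0|^2+t\,(|f|_{V'}^2+\Tr\Q)+2\int_0^t\ps{u}{dw}.
\]
Stop when $E$ reaches $b$ and use Doob's inequality to obtain (4). The Burkholder-Davis-Gundy inequality gives
\[
\E\Bigl[\sup_{t\le T}|u_t|^2+\int_0^T|u|_V^2\,dr\,\Big|\,\F_0\Bigr]\le C_T(1+|u_0|^2).
\]

We prove (2). By this bound and the equation, $u^n$ is bounded in probability in $L^\infty(0,T;H)\cap L^2(0,T;V)$, and
$u^n-w^n$ is bounded in probability in $W^{1,4/3}(0,T;V')$. The law of $w^n$ is fixed. As in \cite{FG}, the laws of
$u^n$ are tight in $\Omega\cap L^2_{\rm loc}([0,\infty);H)$, and by interpolation they are tight in $\U$.

By Skorokhod's theorem we may assume that $u^n\to u$ in $\U$, $u_0^n\to u_0$ in $H$ and $\sigma_k^n\to\sigma_k$, almost
surely. Each $\pi_\lambda w$ is a continuous function of $u\in\U$. Testing with continuous functions of
$u_{\cdot\wedge t}$ and $(\sigma_k\wedge t)_k$, we see that $w$ is a Wiener process for the limit filtration.

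By It\^o's formula for $|\pi_\lambda u|^2$, the process $\int\ps{\pi_\lambda u}{dw}$ is also a continuous function of
$u\in\U$. The remainder $\int\ps{u^n-\pi_\lambda u^n}{dw^n}$ has quadratic variation at most
$\lambda^{-1}\Tr\Q\int|u^n|_V^2$. So the stochastic integrals in \eqref{e:ei} converge locally uniformly in probability,
and almost surely along a subsequence. For a fixed trajectory, a further subsequence satisfies $u^n_s\to u_s$ in $H$ for
$s=0$ and for almost every $s$. For these $s$, outside the exceptional sets of the $u^n$, \eqref{e:ei} passes to the limit
by lower semi-continuity. This proves (2).

The same argument applies to the Galerkin approximations, which satisfy the energy equality, and gives (1).

For (3), stop $\bar u=\bar u^y$ when it leaves a ball of $\W$. Then $B(\bar u,\bar u)$ is bounded in $V'$, so $\bar u$ is
square integrable in $V$ and satisfies \eqref{e:ei} with equality. Apply It\^o's formula to
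$\ps{\pi_\lambda u}{\pi_\lambda\bar u}$ and let $\lambda\to\infty$. The non-linear terms converge because
$|\ps{B(u,u)}{z}|\le C|u|_V^2|z|_\W$. Add the two energy relations and subtract twice the resulting identity. All terms
containing $f$, $w$ or $\Q$ cancel, and $d=u-\bar u$ satisfies
\[
|d_t|^2+2\int_0^t|d|_V^2\,dr\le2\int_0^t\ps{B(d,d)}{\bar u}\,dr
\le C\int_0^t|d|^{1/4}|d|_V^{7/4}|\bar u|_\W\,dr .
\]
Young's inequality and Gronwall's lemma give $d=0$.
\end{proof}

\section{Short time smoothing for strong solutions}\label{s:strong}

The process $z_t=\int_0^t\e^{-(t-r)A}(f\,dr+dw_r)$ has continuous trajectories in $\W$. For the stochastic part this follows
from the factorisation method \cite{DPZ}, since the Hilbert-Schmidt norm of $A^{3/8}\e^{-tA}\Q^{1/2}$ is at most $Ct^{-3/8}$.
From $\W\subset L^4$ we get $|B(x,x')|_{V'}\le C|x|_\W|x'|_\W$, and therefore
\begin{equation}\label{e:bilinear}
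|\e^{-tA}B(x,x')|_\W\le Ct^{-7/8}|x|_\W|x'|_\W .
\end{equation}
By the contraction principle, the equation
\[
\bar u_t=\e^{-tA}y+z_t-\int_0^t\e^{-(t-r)A}B(\bar u_r,\bar u_r)\,dr
\]
has a unique maximal solution $\bar u^y\in C([0,T_y);\W)$. It is a measurable, non-anticipating function of $(y,z)$.

\begin{proof}[Proof of Lemma \ref{l:smooth}]
Let $R\ge1$ and $|y|_\W\le R$. If $s$ is small, depending on $R$, and $\sup_{t\le s}|z_t|_\W\le\frac12$, then
\eqref{e:bilinear} shows that $T_y>s$ and $|\bar u^y_t|_\W<R+1$ on $[0,s]$. The non-linear term is then $O(s^{1/8})$. This
proves (1) and the first bound in (2).

Let also $|y'|_\W\le R$. Write $\bar u=\bar u^y$, and let $\varsigma$ be the first time at which $|\bar u|_\W=R+1$. For small
$s$ we have $\Pb[\varsigma\le s]\le\eta$. Fix $m>1/(1-\beta)$ and set
\[
\gamma_t=(s-t)^{-m},\qquad\Gamma_t=\int_0^t\gamma_r\,dr .
\]
On $[0,s\wedge\varsigma)$ consider the equation
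\[
\dot\rho+A\rho+\gamma_t\pi_{\gamma_t}\rho+B(\bar u,\rho)+B(\rho,\bar u)+B(\rho,\rho)=0,
\qquad\rho_0=y'-y .
\]
The operators $A+\gamma\pi_\gamma$ commute, and $A+\gamma\pi_\gamma\ge\frac12(A+\gamma)$. So the propagator of the linear part
from $r$ to $t$ obeys \eqref{e:bilinear}, with $t-r$ in place of $t$ and with the extra factor $\e^{-(\Gamma_t-\Gamma_r)/2}$. If
$Rs^{1/8}$ is small, the contraction principle in the norm $\sup_t\e^{\Gamma_t/2}|\rho_t|_\W$ gives an adapted solution with
\[
|\rho_t|_\W\le2\e^{-\Gamma_t/2}|y-y'|_\W .
\]
Put $h_t=\gamma_t\pi_{\gamma_t}\rho_t$ for $t<s\wedge\varsigma$, and $h_t=0$ afterwards. By Assumption \ref{a:noise},
\[
|\Q^{-1/2}h_t|\le C\gamma_t\exp\bigl(\gamma_t^\beta-\tfrac12\Gamma_t\bigr)|y-y'|_\W\le C_s|y-y'|_\W ,
\]
because $\beta m<m-1$. By Girsanov's theorem and Pinsker's inequality, the laws of $w$ and of $w'=w-\int_0^\cdot h\,dr$ are within
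$C_s|y-y'|_\W$ of each other in total variation.

On $\{\varsigma>s\}$, the process $\bar u+\rho$ is the mild solution starting at $y'$ and driven by $w'$. It equals $\bar u_s$ at
time $s$, since $\Gamma_t\to\infty$ as $t\uparrow s$. Hence, for every Borel set $\Delta\subset\W$,
\[
p_s(y',\Delta)\ge\Pb[\varsigma>s,\ \bar u_s\in\Delta]-C_s|y-y'|_\W\ge p_s(y,\Delta)-\eta-C_s|y-y'|_\W .
\]
Exchanging $y$ and $y'$ completes the proof of (2).

For (3) we may assume that $\mu$ and $\mu^n$ are probability measures, since the masses converge and the case $\mu=0$ is trivial.
Choose an open ball $K$ of $\W$ with $\mu(K)\ge1-\frac\eta2$, and apply (2) with $\frac\eta2$. This gives the first bound. For the
second, take random variables $y^n\to y$ in $\W$ with laws $\mu^n$ and $\mu$, and use
$\|\mu^np_s-\mu p_s\|\le\E\|p_s(y^n,\cdot)-p_s(y,\cdot)\|$.
\end{proof}

\end{document}
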